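\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}[lemma]{Claim}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\Bin}{\mathrm{Bin}}

\begin{document}
\title{Optimal ordering with multiple selections is PSPACE-complete}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A player probes independent random variables with known distributions, in an order of her choice, and accepts or rejects each one on the spot. When she may accept only one, a fixed order is optimal, and Agrawal, Sethuraman and Zhang showed that finding it is NP-hard. We determine the complexity of the problem when she may accept $k$. It is PSPACE-complete, even if every distribution has at most four support points. With supports of polynomial size, it is PSPACE-hard to approximate the optimal reward within an inverse-polynomial error, so the known PTAS cannot be improved to an FPTAS unless $\mathrm P=\mathrm{PSPACE}$. Both results carry over to sequential posted pricing of identical items. The proofs start from an instance in which all orders are equally good, and encode a quantified formula in a small perturbation of the distributions. The same method shows that minimizing the expected total completion time of independent jobs on two identical machines is PSPACE-hard.
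\end{abstract}

\section{Introduction}

Suppose that a player faces $N$ independent nonnegative random variables whose distributions she knows, and may keep at most $k$ of them. She probes one variable at a time, sees its value, and must accept or reject it before going on. Her reward is the sum of the accepted values. If the order is given, backward induction over $O(Nk)$ states finds her best policy.

This paper concerns the case in which she also chooses the order. A firm with $k$ openings decides whom to interview next. A seller with $k$ identical items decides which buyer to approach next, and at what price. The second example is the sequential posted-price mechanism, a basic model in Bayesian mechanism design \cite{CHMS,CEGMM}.

For $k=1$ the problem has a simple structure. Hill \cite{Hill} proved that an order fixed in advance is optimal, so an optimal policy has a short description and the decision problem lies in NP. Agrawal, Sethuraman and Zhang \cite{ASZ} proved that it is NP-hard for three-point distributions. For larger $k$, each acceptance may change the best order of the remaining variables. If $k$ is constant, there are only polynomially many histories of acceptances and rejections, and the problem is still in NP. How hard is it for general $k$? Does some analogue of Hill's theorem survive? Can the known approximation scheme \cite{CEGMM} be made fully polynomial?

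There are reasons to expect the problem to remain mild. The variables are independent, the only constraint is a count, and one observation says nothing about the others. Related PSPACE-hardness proofs store a formula in a graph or in correlations, and neither is available here. If the player may return to variables she has passed over, an index policy is optimal even with probing costs \cite{Weitzman,Singla}.

\paragraph{Our contributions.} We show that the freedom to choose the order takes the problem from polynomial time all the way to PSPACE-completeness. Our results are as follows.
\begin{itemize}
\item \textbf{PSPACE-completeness for four-point distributions (Theorem \ref{th:exact} in \S\ref{sec:exact}).} Deciding whether the optimal reward reaches a given target is PSPACE-complete, even when every support has at most four points.
\item \textbf{Hardness of approximation (Theorem \ref{th:approx} in \S\ref{sec:approx}).} For every fixed $\delta>0$, approximating the optimal reward within a factor $1-N^{-\delta}$ is PSPACE-hard, even when all numbers in the input are polynomially bounded.
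\item \textbf{Posted prices and short policies (\S\ref{sec:cons}).} Both theorems hold for the optimal adaptive posted-price mechanism with $k$ identical items. Unless $\mathrm{PSPACE}=\mathrm{NP}^{\mathrm{PP}}$, optimal policies do not have polynomial-size circuits, which rules out any succinct analogue of Hill's theorem.
\item \textbf{Ordering jobs on two machines (Theorem \ref{th:sched} in \S\ref{sec:sched}).} Minimizing the expected total completion time of independent jobs on two identical machines is PSPACE-hard.
\end{itemize}

The reductions share one idea. When the random variables are identically distributed, all orders tie, and the state of the process follows a Markov chain that the player cannot influence. After a small perturbation, the first-order change in the reward is a sum of bonuses, each depending on which variable is used in which state. We show that these bonuses can be prescribed almost freely. Each variable is used only once, so the set of unused variables acts as a memory, and the Markov chain supplies the opponent's moves.

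\subsection{Related Work}

\noindent\textbf{Optimal ordering for one selection.} Besides their hardness result, Agrawal et al.\ \cite{ASZ} give a quadratic-time algorithm for two-point distributions and an FPTAS for three-point distributions with a common right endpoint. Their reduction also exploits a tie: the variables have equal conditional means, so that only a partition of them matters. Xiao, Liu and Huang \cite{XLH} prove NP-hardness for single-item posted pricing. Fu, Li and Xu \cite{FLX} give a PTAS, and efficient schemes appear in \cite{LPPSS,SS}. For the comparison with the prophet, Peng and Tang \cite{PT} recently obtained the ratio $0.745$.

\smallskip\noindent\textbf{Multiple selections.} Chakraborty et al.\ \cite{CEGMM} give a PTAS for the optimal adaptive posted-price mechanism with any number of identical items. The correspondence between pricing and stopping that we use is standard; see \cite{CFPV}. We know of no earlier hardness result for either problem beyond NP-hardness.

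\smallskip\noindent\textbf{Hardness of stochastic dynamic programs.} Games against nature were introduced by Papadimitriou \cite{Papa}. Dean, Goemans and Vondr\'ak \cite{DGV} prove PSPACE-hardness for variants of stochastic knapsack. Papadimitriou, Pollner, Saberi and Wajc \cite{PPSW} prove it for online stochastic matching, and DeHaan and Pashkovich \cite{DP} for online selection in graphic matroids. We borrow from \cite{PPSW} the device of recording an assignment by consuming literals and then testing a clause. Our task is to create such a matching game in a problem that has no graph. Teng and Yang \cite{TY} show that optimal stopping in a uniformly random order is \#P-hard.

\smallskip\noindent\textbf{Stochastic scheduling.} Moseley, Pruhs, Uetz and Zhou \cite{MPUZ} recently proved \#P-hardness results for minimizing expected completion times on parallel machines. Hwang \cite{Hwang} proved \#P-hardness for Bernoulli jobs on two machines. To our knowledge, PSPACE-hardness was not known for independent jobs on identical machines.

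\section{Preliminaries}\label{sec:prelim}

Every distribution is given as a list of rational values and probabilities. A variable is \emph{$r$-point} if its support has at most $r$ points. We write $x^+=\max(x,0)$, and $\Bin(m)$ for the number of heads in $m$ fair tosses.

\begin{definition}[Optimal ordering with $k$ selections]
We are given $N$ independent nonnegative variables and an integer $k$. A policy repeatedly chooses an unprobed variable, observes it, and irrevocably accepts or rejects it, accepting at most $k$ in all. Each choice may depend on the past. Let $\OPT$ be the largest expected sum of accepted values. The decision problem asks whether $\OPT\ge\tau$ for a given rational $\tau$.
\end{definition}

Let $V(R,u)$ be the optimal reward when the set $R$ is unprobed and $u$ selections remain. Then $V(\emptyset,u)=V(R,0)=0$ and, writing $R'=R\setminus\{i\}$,
\begin{equation}\label{eq:dp}
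V(R,u)=\max_{i\in R}\Big\{V(R',u)+E\big[\big(X_i-V(R',u)+V(R',u-1)\big)^+\big]\Big\}.
\end{equation}
The recursion has depth $N$. Every $V(R,u)$ is an integer multiple of the reciprocal of the product of all denominators in the input, so it has polynomial length. Hence the problem is in PSPACE.

\paragraph{Paid rejections.} Our instances consist of variables $X_1,\dots,X_n$ with values in $[0,1]$, together with deterministic variables $1>c_1\ge\dots\ge c_n\ge0$, where $c_1>0$. We set $k=n$. A policy that accepts $n-f$ of the $X_i$ gains at most $c_1+\dots+c_f$ from the deterministic variables. It can gain exactly this amount by probing them last, and probing them earlier reveals nothing. So $\OPT$ is the value of the following problem: \emph{probe all the $X_i$, accept any number of them, and receive $c_f$ for the $f$-th rejection.}

Suppose for a moment that each $X_i$ is $0$ or $1$ with equal probability. Then it is optimal to accept exactly the ones, in any order, and the value is
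\[
U=n/2+E[c_1+\dots+c_{\Bin(n)}].
\]
After $s$ acceptances and $f$ rejections, the acceptance threshold for the next variable is
\begin{equation}\label{eq:theta}
\theta(s,f)=E[c_{f+1+\Bin(m)}],\qquad m=n-1-s-f .
\end{equation}
Let $\theta_{\min}$ be the least positive threshold. We now describe the game that appears when this instance is perturbed.

\begin{definition}[Token game]
A \emph{reward function} has the form
\begin{equation}\label{eq:reward}
r(\theta)=\sum_a w_a(\mu_a-\theta)^+ + b\cdot\mathbf 1[\theta=0],\qquad w_a>0,\quad \mu_a\in(0,1),\quad b\ge0 .
\end{equation}
The $\mu_a$ are its \emph{kinks}, and $b+\sum_a w_a$ is its \emph{size}. In the token game there are $n$ tokens with reward functions $r_1,\dots,r_n$, and the state $(s,f)$ starts at $(0,0)$. In each of $n$ steps, the player spends an unused token $i$ and earns $r_i(\theta(s,f))$. A fair coin then adds one to $s$ or to $f$. Let $G$ be her optimal expected total.
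\end{definition}

Given $\varepsilon>0$, we associate with the reward function \eqref{eq:reward} the variable
\begin{equation}\label{eq:X}
X=\begin{cases}
1 & \text{w.p. } 1/2,\\
\mu_a & \text{w.p. } \varepsilon w_a,\ \text{for each kink},\\
\varepsilon b/\pi & \text{w.p. } \pi:=1/2-\varepsilon\sum_a w_a .
\end{cases}
\end{equation}
In particular, a reward function with two kinks gives a four-point variable.

\begin{lemma}[Perturbation]\label{lem:pert}
Let $r_1,\dots,r_n$ have size at most $Q$, and let $\varepsilon Q(n+4)\le\theta_{\min}$. If $X_1,\dots,X_n$ are defined by \eqref{eq:X}, then
\[
|\OPT-U-\varepsilon G|\le\varepsilon^2Q^2n^2 .
\]
\end{lemma}
The proof, in Appendix \ref{app:pert}, compares the two dynamic programs step by step.

For a function $H$, put
\[
\bar H=\sum_{s+f<n}\binom{s+f}{s}2^{-s-f}H(\theta(s,f)).
\]
The player does not influence the state. Therefore, if we call $H(\theta)-r_i(\theta)$ the \emph{loss} of a step, then
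\begin{equation}\label{eq:loss}
G=\bar H-(\text{minimum expected total loss}).
\end{equation}

\section{Hardness of optimal ordering}\label{sec:exact}

\begin{theorem}\label{th:exact}
Optimal ordering with $k$ selections is PSPACE-complete, even when every variable is four-point.
\end{theorem}

We reduce from quantified Boolean formulas \cite{SM}. The input is
\[
\varphi=\mathsf Q_1x_1\cdots\mathsf Q_qx_q\ (C_1\wedge\dots\wedge C_h),
\]
where each $\mathsf Q_i$ is $\exists$ or $\forall$, each clause is a nonempty set of literals, and $q,h\ge1$. Put
\[
M=\sum_j|C_j|,\qquad T=2q+2h+M,\qquad F=q+h+1,\qquad L=20T,\qquad n=2LF.
\]
We first encode $\varphi$ in a combinatorial game on the states. We then realize this game by reward functions with two kinks.

\subsection{A game on a board}

The \emph{board} is the set of states with $0\le s<L$ and $0\le f<F$. A \emph{row} is a set of states with the same $f$. Since neither coordinate decreases, a walk that leaves the board never returns.

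There is a token for each of the $2q$ literals, and a token $(j,\ell)$ for each occurrence of a literal $\ell$ in a clause $C_j$. We partition the board into \emph{cells}, each an interval of one row, and say which tokens \emph{belong} to each cell.
\begin{itemize}
\item \emph{Variable cells.} If $x_i$ is existential, the state $(i,i-1)$ is a cell, and both $x_i$ and $\neg x_i$ belong to it. If $x_i$ is universal, $(i,i-1)$ is a cell whose only token is $x_i$, and $(i-1,i)$ is a cell whose only token is $\neg x_i$.
\item \emph{Clause cells.} For $j=1,\dots,h$, the state $(q+j,\,q+h-j)$ is a cell. Its tokens are $(j,\ell)$ for $\ell\in C_j$.
\item \emph{Test cells.} Let $n_\ell$ be the number of occurrences of the literal $\ell$. Split the $M$ consecutive states $(q+h,q+h),\dots,(q+h+M-1,q+h)$ into one interval of length $n_\ell$ for each $\ell$ that occurs. The tokens of this cell are $\ell$ and the $n_\ell$ tokens $(j,\ell)$.
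\item Every other state of the board is a cell with one new token of its own.
\end{itemize}
This uses at most $2q+M+LF\le n$ tokens. We add tokens that belong to no cell until there are exactly $n$. Observe that \emph{each token belongs to at most two cells}. The player makes a \emph{mistake} if, at a state of the board, she spends a token that does not belong to its cell.

\begin{claim}\label{cl:board}
If $\varphi$ is true, some strategy never makes a mistake. If $\varphi$ is false, then against every deterministic strategy some sequence of at most $T$ coin outcomes forces a mistake.
\end{claim}
\begin{proof}
Suppose $\varphi$ is true. The player fixes the value of $x_i$ when $s+f=2i-1$. For existential $x_i$ she follows a winning strategy for $\varphi$. For universal $x_i$ she declares it false if the state is $(i,i-1)$, and true otherwise. At a variable cell she spends the false literal. The resulting assignment satisfies every clause.

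All clause cells have $s+f=2q+h$, so the walk visits at most one of them. There she spends a token $(j,\ell)$ with $\ell$ true. Now consider the test cell of a literal $\ell$. If $\ell$ is false, none of the tokens $(j,\ell)$ has been spent. If $\ell$ is true, the token $\ell$ is unspent, and at most one token $(j,\ell)$ has been spent. In both cases at least $n_\ell$ tokens of the cell remain, which is enough. At every other cell she spends its own token.

Suppose $\varphi$ is false, and consider a strategy that makes no mistake. We choose the coins adaptively. From $(i-1,i-1)$, move to a variable cell of $x_i$ and then to $(i,i)$. Declare false the literal spent at that cell. For universal $x_i$, the choice of cell determines the value, and we choose it according to a strategy that falsifies $\varphi$. On reaching $(q,q)$, some clause $C_j$ is false and all false literals have been spent.

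Move to the cell of $C_j$. The player spends some $(j,\ell)$, and $\ell$ is false. Then move to $(q+h,q+h)$ and along that row through all the test cells. The test cell of $\ell$ has $n_\ell$ states but at most $n_\ell-1$ unspent tokens, a contradiction. The path uses fewer than $T$ tosses.
\end{proof}

\subsection{Realizing the game}

Let $d=2^{-(n+3)}$. Set $c_f=d^f$ for $f\le F$, and $c_f=0$ for $f>F$.

\begin{claim}\label{cl:real}
One can compute in polynomial time a function $H$ and reward functions $r_1,\dots,r_n$, each with at most two kinks, such that:
\begin{enumerate}
\item[(i)] every loss lies in $[0,n]$;
\item[(ii)] every token has loss $0$ at states with $f\ge F$;
\item[(iii)] on the board, a mistake has loss at least $1/4$, and any other move has loss $0$.
\end{enumerate}
\end{claim}
\begin{proof}
By \eqref{eq:theta}, $\theta(s,f)=0$ when $f\ge F$. For $f<F$, let $z(s,f)=2^{-m}d^{f+1}$, where $m=n-1-s-f$. This is the contribution of the event $\Bin(m)=0$ to \eqref{eq:theta}. The remaining terms sum to at most $z\cdot 2^md\le z/16$, so
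\[
z\le\theta\le\tfrac{17}{16}z .
\]
The numbers $z(s,f)$ are distinct powers of two. They increase along each row, and those in row $f+1$ are all smaller than those in row $f$. Thus we can number the cells $1,\dots,\rho$, with $\rho\le n$, so that every $z$ in cell $a+1$ is at least twice every $z$ in cell $a$.

Let $y_a$ be $3/2$ times the largest $z$ in cell $a$, and put $y_0=0$. Then $y_1<\dots<y_\rho<1$, and every threshold $\theta$ in cell $a$ satisfies
\begin{equation}\label{eq:sep}
\tfrac43\,y_{a-1}\le\theta\le\tfrac{17}{24}\,y_a .
\end{equation}
Define
\[
H(\theta)=\sum_{a=1}^{\rho}(1-\theta/y_a)^+,\qquad
\lambda_a(\theta)=\sum_{e=a}^{\rho}(1-\theta/y_e)\quad(1\le a\le\rho+1).
\]
Here $\lambda_{\rho+1}=0$. We have $H=\max_a\lambda_a$, and $H=\lambda_a$ on cell $a$. Also, by \eqref{eq:sep}, at a threshold $\theta$ in cell $a$,
\begin{equation}\label{eq:gap}
\begin{aligned}
H(\theta)-\lambda_e(\theta)&\ge 1-\theta/y_a\ge 7/24 &&\text{if } e>a,\\
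H(\theta)-\lambda_e(\theta)&\ge \theta/y_{a-1}-1\ge 1/3 &&\text{if } e<a.
\end{aligned}
\end{equation}

Let $g_i$ be the maximum of $0$ and the lines $\lambda_a$ of the cells to which token $i$ belongs. This function is convex and nonincreasing, has at most three linear pieces, and vanishes on $[y_\rho,1]$. It is therefore a sum of at most two terms $w(\mu-\theta)^+$ with $w>0$ and $\mu\in(0,1)$. Put
\[
r_i(\theta)=g_i(\theta)+(\rho-g_i(0))\,\mathbf 1[\theta=0].
\]
Then $0\le r_i\le H\le\rho$, which gives (i). Next, $r_i(0)=\rho=H(0)$, which gives (ii). Finally, (iii) follows from \eqref{eq:gap}. Each $r_i$ has size at most $Q:=\rho+\sum_a1/y_a$, and all the numbers involved have polynomial length.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:exact}]
Let $\gamma=2^{-T}/16$. If $\varphi$ is false, Claims \ref{cl:board} and \ref{cl:real} show that the expected total loss is at least $2^{-T}/4=4\gamma$.

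If $\varphi$ is true, a strategy without mistakes can lose only at states with $s\ge L$ and $f<F$. To reach such a state, fewer than $F$ of the first $L$ tosses must increase $f$. By Markov's inequality applied to $2^{-\Bin(L)}$, this has probability at most $2^F(3/4)^L\le2^{-7T}$. The total loss never exceeds $n^2\le1600T^4$. Since $T\ge5$, the expected total loss is at most $1600T^42^{-7T}\le\gamma$.

Take
\[
\varepsilon=\min\Big\{\frac{\gamma}{Q^2n^2},\ \frac{\theta_{\min}}{Q(n+4)}\Big\},
\]
and define four-point variables by \eqref{eq:X}. By Lemma \ref{lem:pert} and \eqref{eq:loss}, if $\varphi$ is true then $\OPT\ge U+\varepsilon(\bar H-2\gamma)$. If $\varphi$ is false then $\OPT\le U+\varepsilon(\bar H-3\gamma)$. The instance and the target $\tau=U+\varepsilon(\bar H-2\gamma)$ can be computed in polynomial time. Membership in PSPACE was shown in \S\ref{sec:prelim}.
\end{proof}

\section{Hardness of approximation}\label{sec:approx}

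The gap in the last section is exponentially small. Allowing larger supports makes it inverse polynomial.

\begin{theorem}\label{th:approx}
For every fixed $\delta>0$, it is PSPACE-hard to approximate $\OPT$ within a factor $1-N^{-\delta}$. This holds even when all values and probabilities are ratios of integers bounded by a polynomial in $N$. In particular, there is no FPTAS for $\OPT$ unless $\mathrm P=\mathrm{PSPACE}$.
\end{theorem}

In a \emph{stochastic formula} $C_1\wedge\dots\wedge C_h$, the variables $x_1,\dots,x_q$ are set in order, each either by the player or by a fair coin. Its value is the largest achievable probability of satisfying all clauses. We use the following fact: \emph{it is PSPACE-hard to distinguish value $1$ from value at most $1/2$.} Indeed, every language in PSPACE has a public-coin interactive proof with perfect completeness and soundness $1/2$ \cite{Shamir,Shen}. The verifier's final test can be written as clauses, using auxiliary variables that the player sets last.

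\begin{proof}[Proof of Theorem \ref{th:approx}]
Given such a formula, let $n=2q+2h^2$ and $c_f=(2n-f)^2/(4n^2)$. Computing the mean and variance in \eqref{eq:theta} gives
\[
16n^2\,\theta(s,f)=(2n+2s+m)^2+m,\qquad m=n-1-s-f.
\]
Since $m<n$, this integer determines $2n+2s+m$ and $m$, and hence the state. So the thresholds are distinct multiples of $\eta=1/(16n^2)$ in $[1/4,1)$.

There are $2q$ literal tokens and $2h^2$ spare tokens. At a state with $t=s+f$, the following tokens are \emph{allowed}.
\begin{itemize}
\item If $1\le t\le q$ and the player sets $x_t$: the tokens $x_t$ and $\neg x_t$.
\item If $1\le t\le q$ and a coin sets $x_t$: only $x_t$ if $f$ is even, and only $\neg x_t$ if $f$ is odd.
\item If $t=q+2h^2$: the literals of $C_j$, where $j\equiv f\pmod h$.
\item Otherwise: all tokens.
\end{itemize}

Let $H(\theta)=(1-\theta)^2$. Its tangent at $\theta_0$ is $H(\theta)-(\theta-\theta_0)^2$. Let $r_i$ be the maximum of $0$ and the tangents at the thresholds of the states where token $i$ is allowed. This is a reward function with $b=0$ and size at most $2$. Its kinks are multiples of $\eta/2$, and its weights are multiples of $2\eta$. An allowed token has loss $0$, and any other token has loss at least $\eta^2$.

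Regard the literal spent at time $t\le q$ as false. The parity of $f$ at time $t$ is uniform given the first $t-1$ tosses, so these steps simulate the stochastic formula. If its value is $1$, the player follows an optimal strategy for it and spends spare tokens at the $2h^2$ unrestricted steps before time $q+2h^2$. At that time she spends a true literal. Her loss is $0$.

Suppose the value is at most $1/2$. With probability at least $1/2$, by time $q$ the player has either incurred a loss or spent all the literals of some clause. For $0\le i<h$,
\[
\Pr[\Bin(2h^2)=h^2+i]
=\binom{2h^2}{h^2}4^{-h^2}\prod_{u=1}^{i}\Big(1-\frac{2u-1}{h^2+u}\Big)
\ge\frac1{2h}\Big(1-\frac{i^2}{h^2}\Big)\ge\frac1{2h^2}.
\]
So, given the first $q$ tosses, each clause is the one tested with probability at least $1/(2h^2)$. The expected total loss is therefore at least $\gamma:=\eta^2/(4h^2)$.

Apply Lemma \ref{lem:pert} with $Q=2$ and $\varepsilon=\gamma/(16n^2)$. In the first case $\OPT\ge U+\varepsilon\bar H-\varepsilon\gamma/4$, and in the second $\OPT\le U+\varepsilon\bar H-3\varepsilon\gamma/4$. Since $\OPT\le n$, the relative gap is at least $\varepsilon\gamma/(2n)$, which is inverse polynomial. Adding polynomially many variables equal to $0$ makes $N^{-\delta}$ smaller than this gap.
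\end{proof}

\section{Posted prices and short policies}\label{sec:cons}

In sequential posted pricing, a seller has $k$ identical items and faces buyers with independent values of known distribution. She approaches each buyer at most once, choosing both the buyer and the price adaptively. A buyer purchases one item if his value is at least the price. The seller maximizes expected revenue.

\begin{corollary}
Theorems \ref{th:exact} and \ref{th:approx} hold for the optimal revenue of sequential posted pricing.
\end{corollary}
\begin{proof}
Replace a variable $X$ with support $x_1>\dots>x_r$ by a buyer whose value $v$ equals $p_j=E[X\mid X\ge x_j]$ with probability $\Pr[X=x_j]$. The $p_j$ are strictly decreasing, so $\Pr[v\ge p_j]=\Pr[X\ge x_j]$. For every $\Delta\ge0$,
\[
\max_p\ \Pr[v\ge p]\,(p-\Delta)=\max\Big\{0,\ \max_jE\big[(X-\Delta)\mathbf 1[X\ge x_j]\big]\Big\}=E[(X-\Delta)^+].
\]
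Hence the optimal revenue satisfies recursion \eqref{eq:dp}. Support sizes are unchanged, and the numbers from Theorem \ref{th:approx} remain polynomially bounded. The seller's recursion can be evaluated in polynomial space in the same way as \eqref{eq:dp}.
\end{proof}

\begin{corollary}
Suppose every four-point instance has an optimal policy computed by a Boolean circuit of size polynomial in the input length. Then $\mathrm{PSPACE}=\mathrm{NP}^{\mathrm{PP}}$.
\end{corollary}
\begin{proof}
To decide whether $\OPT\ge\tau$, guess a circuit that maps histories to actions, and treat an illegal action as stopping. After scaling by a common denominator, its expected reward is a \#P function of the circuit and the instance. So the problem lies in $\mathrm{NP}^{\#\mathrm P}=\mathrm{NP}^{\mathrm{PP}}$. Now apply Theorem \ref{th:exact}.
\end{proof}

\section{Ordering jobs on two machines}\label{sec:sched}

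The method applies outside optimal stopping. Consider $n$ jobs with independent positive integer lengths of known distribution, and two identical machines. A policy decides when to start each job, using only what has happened so far, and may leave a machine idle. A job runs without interruption, and its length becomes known when it ends. The cost is the expected sum of the completion times.

\begin{theorem}\label{th:sched}
It is PSPACE-hard to decide whether the minimum cost is at most a given rational, even when all lengths lie in $\{1,\dots,2n\}$.
\end{theorem}

Call a job \emph{ordinary} if its length is $1$ or $2$ with equal probability. Call a policy \emph{greedy} if it never leaves a machine idle while a job waits. When all jobs are ordinary, all greedy policies have the same cost $U$.

List the starts of such a schedule in order, and let $m$ be the number of jobs still waiting after a given start. The start has type
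\begin{itemize}
\item $I_m$ if the other machine is idle;
\item $S_m$ if the other machine began a job at the same instant;
\item $O_m$ if the other machine began its current job one unit earlier.
\end{itemize}
Two simultaneous starts are listed as $I_{m+1},S_m$. The first start has type $I_{n-1}$, and $I_{m+1}$ is always followed by $S_m$. Each of $S_m$ and $O_m$ is followed by $I_{m-1}$ or $O_{m-1}$ with equal probability. The choice of jobs does not affect this chain.

Give the types $I_m$, $S_m$ and $O_m$ the \emph{index} $D=2m-2$, $2m$ and $2m-1$, respectively, replacing a negative index by $0$. Let $\Phi_D(x)$ be the change in the cost of a greedy schedule when the job being started has length $x$ instead of being ordinary. This depends only on $D$: the types $I_{m+1}$ and $S_m$ describe the same situation, and $\Phi_0(x)=x-3/2$. The values $\Phi_D(x)$ can be computed in polynomial time, by recursion on the number of waiting jobs and the difference between the times at which the machines become free.

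\begin{claim}\label{cl:indep}
On $\{3,\dots,2n\}$, the functions $\Phi_0,\dots,\Phi_3$ are affine, and the functions $1,x,\Phi_4,\dots,\Phi_{2n-4}$ are linearly independent.
\end{claim}
\begin{proof}
Let $D\ge1$. If all waiting jobs ran on the other machine, the last of them would start at most $D$ units from now, with equality when all the ordinary lengths are as large as possible. For $x\ge D$ the greedy start times are exactly these start times, so $\Phi_D(x)=x+\beta_D$ for a constant $\beta_D$. This gives the first assertion.

Now let $D\ge4$ and $x=D-1$. No job starts later than before, and with positive probability the last one starts earlier. Thus $\Phi_D(x)-x-\beta_D$ vanishes for $x\ge D$ and is nonzero at $x=D-1$. These functions form a triangular system. They all vanish on $\{2n-1,2n\}$, where $1$ and $x$ are independent.
\end{proof}

The next claim plays the role of Lemma \ref{lem:pert}. It is proved in Appendix \ref{app:sched}.

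\begin{claim}\label{cl:first}
Let $\nu_1,\dots,\nu_n$ be nonnegative functions on $\{3,\dots,2n\}$ with a common sum $\Lambda$. Let job $j$ have length $x$ with probability $\varepsilon\nu_j(x)$, and be ordinary otherwise. Let $K$ be the minimum, over greedy policies run on ordinary jobs, of
\[
E\Big[\sum_j\sum_x\nu_j(x)\,\Phi_{D_j}(x)\Big],
\]
where $D_j$ is the index at which job $j$ starts. Put $B=2n^3$ and $\alpha=\varepsilon n\Lambda$. If $\alpha\le2^{-n}/(4B)$, then the minimum cost differs from $U+\varepsilon K$ by at most $2\alpha^2B$.
\end{claim}

\begin{proof}[Proof of Theorem \ref{th:sched}]
Take a quantified formula $\varphi$ as in \S\ref{sec:exact}. Consider a game with $\ell=q+h$ rounds, whose tokens are the literals and $z_1,\dots,z_h$. In round $u$ an opponent presents one of two sets $P_u^0,P_u^1$, and the player must spend an unused token from it.
\begin{itemize}
\item For existential $x_u$, both sets are $\{x_u,\neg x_u\}$.
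\item For universal $x_u$, the sets are $\{x_u\}$ and $\{\neg x_u\}$.
\item For $u=q+j$, the sets are $P_u^0=\{z_j\}$ and $P_u^1=C_j\cup\{z_1,\dots,z_{j-1}\}$.
\end{itemize}
If $\varphi$ is true, the player spends false literals in the first $q$ rounds, following a winning strategy. The first time that a set $P^1_{q+j}$ is presented, she spends a true literal. Each later time, she spends the token $z_{j'}$ left over from the previous such round $q+j'$.

If $\varphi$ is false, the opponent first forces her to spend all literals of some clause $C_j$. He then presents $\{z_1\},\dots,\{z_{j-1}\}$ and $P^1_{q+j}$, and she cannot answer. Spending extra tokens along the way does not help her.

Create one job for each token, jobs $w_1,\dots,w_\ell$, and $4\ell+1$ spare jobs. Let $n$ be their total number, and put $m_u=n-1-4u$, so that $m_u\ge5$. At index $2m_u-1$, allow only the jobs in $P_u^0$. At index $2m_u$, allow only those in $P_u^1\cup\{w_u\}$. At all other indices, allow every job. Starting a job that is not allowed is a mistake.

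Consider the start with $m=m_u$. If its type is $O$, the player must start a job of $P_u^0$. If its type is $S$, then it and the preceding start both have index $2m_u$. She can use $w_u$ for the earlier one, but needs at least one job of $P_u^1$. If its type is $I$, round $u$ imposes no requirement, and she may play as if $P_u^0$ had been presented. Thus, if $\varphi$ is true, she avoids all mistakes by using spare jobs at the unrestricted starts up to the last round.

From a start of any type with $m=m_u+4$, the chain can reach $O_{m_u+2}$. From there it can reach either $O_{m_u}$ or $S_{m_u}$. So, if $\varphi$ is false, every deterministic greedy policy makes a mistake on some outcome of the lengths. Its expected number of mistakes is at least $2^{-n}$.

By Claim \ref{cl:indep} and Gaussian elimination, we can find signed functions $\nu'_j$ on $\{3,\dots,2n\}$ with $\sum_x\nu'_j(x)=\sum_xx\,\nu'_j(x)=0$ and, for every index $D$,
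\[
\sum_x\nu'_j(x)\,\Phi_D(x)=\mathbf 1[\text{job $j$ is not allowed at index $D$}].
\]
Put $\nu_j=\nu_j'+\kappa$, where $\kappa\ge1$ is a common constant large enough to make these functions nonnegative. Then $K$ equals a constant $K_0$, computable in polynomial time, plus the minimum expected number of mistakes. Take $\varepsilon=2^{-n}/(8n^2\Lambda^2B)$. By Claim \ref{cl:first}, the minimum cost is at most $U+\varepsilon K_0+\varepsilon2^{-n}/4$ if $\varphi$ is true. It is at least $U+\varepsilon K_0+3\varepsilon2^{-n}/4$ if $\varphi$ is false.
\end{proof}

\section{Conclusions and further directions}

With $k$ selections, a fixed order gives a polynomial-time problem, while choosing the order gives a PSPACE-complete one. This already happens for four-point distributions. For general supports a PTAS exists, but an FPTAS does not unless $\mathrm P=\mathrm{PSPACE}$.

We have not settled the smallest support size at which PSPACE-hardness begins. Three-point distributions are NP-hard by \cite{ASZ}. Variables supported on $\{0,b_i\}$ are easy for every $k$, since probing them by decreasing $b_i$ collects the $k$ largest values. Are general three-point, or even two-point, instances PSPACE-hard? Our inapproximability result uses supports of polynomial size, and we do not know whether constant size suffices. Finally, Theorem \ref{th:sched} concerns exact optimization only, and leaves open how well two-machine scheduling can be approximated.

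\appendix
\section{Missing proofs from Section \ref{sec:prelim}}\label{app:pert}

\begin{proof}[Proof of Lemma \ref{lem:pert}]
The hypothesis gives $\varepsilon Q<1/4$. Hence $\pi\ge1/4$ in \eqref{eq:X}, and the atom $\varepsilon b/\pi$ is at most $4\varepsilon Q<1$.

Let $W(R,f)$ be the optimal future reward with paid rejections, when $R$ is unprobed and $f$ rejections have occurred. Here $f+|R|\le n$. For $i\in R$, put $R'=R\setminus\{i\}$, $m=|R'|$ and
\[
\Delta=c_{f+1}+W(R',f+1)-W(R',f).
\]
If a fixed policy for $R'$ makes $J$ rejections, then $c_{f+1}$ plus its reward from $f+1$ exceeds its reward from $f$ by $c_{f+1+J}\in[0,1]$. Hence $0\le\Delta\le1$.

Probing $i$ next is worth $W(R',f)+E[\max(X_i,\Delta)]$. Let $\psi_i(\Delta)=E[(X_i-\Delta)^+\mathbf 1[X_i<1]]$. Since $\Pr[X_i=1]=1/2$,
\[
W(R,f)=\max_{i\in R}\Big\{\tfrac12\big(1+W(R',f)\big)+\tfrac12\big(c_{f+1}+W(R',f+1)\big)+\psi_i(\Delta)\Big\}.
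\]
The function $U_m(f)=m/2+E[c_{f+1}+\dots+c_{f+\Bin(m)}]$ satisfies the same recursion with $\psi_i=0$. So $Z(R,f):=W(R,f)-U_{|R|}(f)$ satisfies
\begin{equation}\label{eq:Z}
Z(R,f)=\max_{i\in R}\Big\{\tfrac12Z(R',f)+\tfrac12Z(R',f+1)+\psi_i(\Delta)\Big\}.
\end{equation}
We have $0\le\psi_i(\Delta)\le\psi_i(0)=\varepsilon r_i(0)\le\varepsilon Q$. By induction, $0\le Z(R,f)\le\varepsilon Q|R|$.

The threshold \eqref{eq:theta} of the current state is $\theta=c_{f+1}+U_m(f+1)-U_m(f)$. Therefore
\[
|\Delta-\theta|=|Z(R',f+1)-Z(R',f)|\le\varepsilon Qn .
\]
We claim that
\begin{equation}\label{eq:step}
|\psi_i(\Delta)-\varepsilon r_i(\theta)|\le\varepsilon^2Q^2n .
\end{equation}
If $\theta=0$, then $c_{f+1}$ and all later payments vanish. So $\Delta=0$, and the left side is zero. If $\theta>0$, then $\Delta\ge\theta_{\min}-\varepsilon Qn\ge4\varepsilon Q$, so the atom $\varepsilon b/\pi$ contributes nothing to $\psi_i(\Delta)$. Thus $\psi_i(\Delta)=\varepsilon r_i(\Delta)$. As $r_i$ is $Q$-Lipschitz on $(0,1]$, \eqref{eq:step} follows.

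The value $G(R,f)$ of the token game satisfies \eqref{eq:Z} with $r_i(\theta)$ in place of $\psi_i(\Delta)$. By \eqref{eq:step} and induction, $|Z(R,f)-\varepsilon G(R,f)|\le\varepsilon^2Q^2n|R|$. Take $R=\{1,\dots,n\}$ and $f=0$.
\end{proof}

\section{Missing proofs from Section \ref{sec:sched}}\label{app:sched}

\begin{proof}[Proof of Claim \ref{cl:first}]
We may restrict attention to deterministic policies that start jobs at integer times. To see this, round every start time of a policy down. The schedule stays feasible and its cost does not increase. At each integer time $t$, the rounded schedule has revealed every completion that occurs before $t+1$ in the original. So the original policy can be simulated on $[t,t+1)$.

Suppose all waiting jobs are ordinary. Under any policy their lengths, listed in order of starting, are independent and ordinary, and are independent of the lengths of the jobs already started. For a given list of lengths, induction along the list shows that no policy starts a job earlier than a greedy policy does. Hence a greedy continuation is optimal, whatever the lengths of the running jobs. Moreover, suppose a policy is not greedy on some outcome in which all jobs are ordinary. On that outcome it delays a start by at least one unit, so its cost on ordinary jobs is at least $U+2^{-n}$.

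The total completion time of a greedy schedule never exceeds $B$. Some job is not ordinary with probability at most $\alpha$. A greedy policy therefore costs at most $U+\alpha B$. A policy of the kind just described costs at least $(1-\alpha)(U+2^{-n})$, which is larger by the bound on $\alpha$. So we need only consider policies $\Pi$ that are greedy on every outcome in which all jobs are ordinary. Let $K_\Pi$ be the expectation in the claim for such a policy.

Condition on job $j$ having length $x\ge3$ and all other jobs being ordinary. Until job $j$ starts, the run has the same distribution as on ordinary jobs. After that, a greedy continuation is optimal. The conditional cost is therefore at least $U+E[\Phi_{D_j}(x)]$, with equality if $\Pi$ is always greedy.

Let $p\le\alpha^2/2$ be the probability that two or more jobs are not ordinary. The outcomes with at most one such job contribute at least
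\[
(1-p)\,U+(1-\varepsilon\Lambda)^{n-1}\,\varepsilon K_\Pi
\]
to the cost, again with equality if $\Pi$ is always greedy. The remaining outcomes contribute a nonnegative amount, which is at most $pB$ for a greedy policy. Since $U\le B$ and $|\varepsilon K_\Pi|\le\alpha B$, every such $\Pi$ costs at least $U+\varepsilon K-2\alpha^2B$. A greedy policy attaining $K$ costs at most $U+\varepsilon K+2\alpha^2B$.
\end{proof}

\end{document}
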